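# Sharp regularity of stable solutions with convex nonlinearities, and the MEMS problem up to dimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\ge0$ be convex and $3\le n\le 9$. We prove that stable solutions of $-\Delta u=f(u)$ satisfy an interior $C^{\alpha_n}$ estimate, independent of $f$, with the optimal exponent $\alpha_n=2-\frac n2+\sqrt{n-1}$. It follows that for $n\le6$ stable solutions stay away from the singularity of every convex, nondecreasing, nonintegrable MEMS nonlinearity. This answers a question of Bruera and Cabré in the convex class. We also prove a universal interior $W^{2,2}$ estimate in every dimension, and show that extremal solutions always belong to $W^{2,2}(\Omega)$.

## 1. Introduction

A solution $u\in C^2(\Omega)$ of $-\Delta u=f(u)$ in $\Omega\subset\mathbb R^n$ is *stable* if
$$\int_\Omega f'(u)\xi^2\le\int_\Omega|\nabla \xi|^2\qquad\text{for all }\xi\in C_c^1(\Omega).$$
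Throughout, $f$ is $C^1$ on an interval containing the range of $u$.

The main examples come from the problem
$$-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
Here $\Omega$ is smooth and bounded. Call $f$ *admissible* if it is positive, nondecreasing and convex on $[0,T)$, and $f,f'\to\infty$ at $T$. The case $T=\infty$ is the Gelfand problem and $T=1$ is the MEMS problem. For admissible $f$, the minimal solutions $u_\lambda$ are classical and stable for $\lambda$ below a critical value $\lambda^*<\infty$. They increase to the *extremal solution* $u^*$ as $\lambda\uparrow\lambda^*$.

### Previous results

**Universal estimates.** Cabré, Figalli, Ros-Oton and Serra [3] proved $\|u\|_{C^{a}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$ for $f\ge0$ and $n\le9$, with a small $a=a(n)>0$. Huang, Zhou and Zou [7] recently treated sign-changing $f$. Their exponents are $\frac12$, $\sqrt2-1$, $\sqrt3-\frac32$ for $n=3,4,5$, and a small number for $6\le n\le9$. For convex nondecreasing $f\geq 0$, Figalli and Franceschini [5] proved a $C^{1,1}$ estimate when $n=2$. For $3\le n\le 9$, sharp estimates were known for radial solutions [2, 11]. To my knowledge, no universal Lipschitz estimate was known for nonradial solutions in any dimension $n\ge3$, even for convex $f$.

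**MEMS.** For $f=(1-u)^{-2}$, the extremal solution is classical when $n\le7$; see Mignot–Puel [8] and, with a variable permittivity, Ghoussoub–Guo [6]. For general $f$ with $\int_0^1f=\infty$, there are singular examples when $n\ge7$. Bruera and Cabré [1] proved regularity for $3\le n\le6$ under the Crandall–Rabinowitz condition
$$\liminf_{t\uparrow1} \frac{f(t)f''(t)}{f'(t)^2}>1,$$
and for $n\le 2$ for all convex nondecreasing $f$. They posed as an open problem whether regularity holds up to dimension 6 with no condition of Crandall–Rabinowitz type. Peng and Villegas [10] settled the radial case. The bounds on the singular set in [5] exclude singularities in dimensions $n\geq3$ only under further asymptotic conditions on $f$.

**Second derivatives.** For $T=\infty$, it is known that $u^*\in W^{1,2+\gamma}(\Omega)$ for some $\gamma>0$ [3], and that $u^*\in W^{2,n/(n-2)}(\Omega)$ for $n\ge5$ (Villegas [12], after Nedev [9]).

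### New results

Set
$$\alpha_n=2-\frac n2+\sqrt{n-1},\qquad p_n=\frac2{\alpha_n}-1 .$$

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|
| $\alpha_n\approx$ | 1.914 | 1.732 | 1.5 | 1.236 | 0.949 | 0.646 | 0.328 |
| $p_n\approx$ | 0.045 | 0.155 | 0.333 | 0.618 | 1.106 | 2.097 | 5.090 |

For $1<a<2$ we write $C^a=C^{1,a-1}$.

**Theorem 1.** *Let $3\le n\le9$ and let $f$ be nonnegative and convex. Every stable solution in $B_1$ satisfies*
$$\|u\|_{C^{\alpha_n}(B_{1/2})}\le C(n)\|u\|_{L^1(B_1)}.$$
*The estimate fails for every larger exponent.*

Rescaling gives a Liouville theorem for such $f$. An entire stable solution with $R^{-n}\int_{B_R}|u|=o(R^{\alpha_n})$ is affine if $3\le n\le6$, and constant if $7\le n\le 9$.

**Theorem 2.** *Let $f\in C^1([0,1))$ be nonnegative, nondecreasing and convex, and let $F(t)=\int_0^tf$. Consider stable solutions with $0\le u<1$.*

*(a) If $3\le n\le6$, every stable solution in $B_1$ satisfies*
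$$F(u)\le C(n)\|u\|_{L^1(B_1)}^2\quad\text{in }B_{1/2}.$$

*(b) Let $3\le n\le9$ and assume*
$$\limsup_{t\uparrow1}\,(1-t)^{p_n}f(t)=\infty. \tag{2}$$
*This holds automatically if $n\le6$ and $\int_0^1f=\infty$. Then stable solutions in $B_1$ satisfy $u\le1-\delta$ in $B_{1/2}$, with $\delta=\delta(n,f)>0$. Stable solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of (1) with $\lambda\ge\lambda_0>0$ satisfy $u\le1-\delta$ in $\Omega$, with $\delta=\delta(\Omega,f,\lambda_0)>0$. In particular, if $f(0)>0$, then $u^*$ is classical.*

Condition (2) is sharp: the interior conclusion of (b) fails for a multiple of $(1-t)^{-p_n}$.

**Theorem 3.** *Let $n\ge2$ be arbitrary.*

*(a) If $f$ is nonnegative and convex, every stable solution in $B_1$ satisfies*
$$\|u\|_{W^{2,2}(B_{1/2})}\le C(n)\|u\|_{L^1(B_1)}.$$

*(b) For every admissible $f$ and every smooth bounded $\Omega$, we have $u^*\in W^{2,2}(\Omega)$.*

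Convexity cannot be dropped from Theorem 3(a), nor from Theorem 1 when $n\le6$. Indeed, the functions $-\varepsilon\log(1+e^{x_1/\varepsilon})$ are monotone, hence stable, solutions for suitable $f_\varepsilon\ge0$, and they converge to $-x_1^+$. I make no claim about MEMS nonlinearities that fail to be convex near $1$.

### The idea

Following Crandall and Rabinowitz [4], Ghoussoub and Guo test stability with a power of the nonlinearity and compare the result with the equation. The resulting bound on the source term keeps $u$ away from $1$. For general $f$, this comparison needs a lower bound on $ff''/f'^2$.

We also test stability, but with the positive part of
$$c=-\Delta_Su-(n-2+\sigma)\,x\cdot\nabla u,$$
where $\Delta_S$ is the spherical Laplacian. If $1-u$ is homogeneous of degree $\sigma$, then $c=|x|^2f(u)$, so the two choices agree on the model singularities. For $c$, however, the gain comes from scaling, and only the sign of $f''$ is used.

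The test function $x\cdot\nabla u$ is central in [3], and $f(u)$ is used in [1, 9]. Rotational derivatives appear in [7]. For the fractional Laplacian, Xiao [13] combines convexity with the positive part of a different, first-order correction of $x\cdot\nabla u$.

## 2. Preliminaries

From now on $f\ge0$ is convex and $u$ is stable. This class is invariant under $u\mapsto u(y+\rho\,\cdot)-\text{const}$, with the corresponding change of $f$. Constants depend only on $n$ unless stated otherwise. Write
$$v=-u,\qquad h=f(u)=\Delta v\ge0,\qquad V=f'(u),\qquad L=\Delta+V,\qquad M=\|u\|_{L^1(B_1)}.$$
Since $h\in C^1$, we have $v\in W^{3,q}_{\rm loc}$ for all $q<\infty$. The operator $\Delta_S=\sum_{i<j}(x_i\partial_j-x_j\partial_i)^2$ commutes with $\Delta$.

**Lemma 4.** *In the sense of distributions, $Lh\ge0$ and $L\Delta_Sv\ge0$. For a smooth vector field $X$,*
$$L(X\cdot\nabla v)=2\,DX:D^2v+\Delta X\cdot\nabla v .$$
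*In particular, $L(x\cdot\nabla v)=2h$.*

*Proof.* For a smooth vector field $Z$, convexity gives $Z^2(f(u))\ge f'(u)Z^2u$. This is the chain rule when $f$ is smooth. In general it follows by approximating $f$ locally in $C^1$ by smooth convex functions. Hence $\Delta h\ge V\Delta u=-Vh$ and $\Delta\Delta_Sv=\Delta_Sh\ge -V\Delta_Sv$. The last formula follows from $L\partial_iv=0$. ∎

**Lemma 5.** *Let $c\in W^{1,2}_{\rm loc}\cap C^0$ satisfy $Lc\ge g$, with $g$ locally bounded. Then for $\eta\in C^1_c$,*
$$\int g\,c^+\eta^2\le\int c^2|\nabla\eta|^2.$$

*Proof.* Testing with $c^+\eta^2$ gives
$$\int gc^+\eta^2\le\int V(c^+\eta)^2-\int|\nabla(c^+\eta)|^2+\int (c^+)^2|\nabla\eta|^2.$$
Now use stability. ∎

We will always combine this with $hc^+\ge hc$, which holds because $h\ge0$.

The next lemma is standard.

**Lemma 6.** *Let $n\ge3$ and $a\in(0,2)\setminus\{1\}$. Suppose $\int_{B_r(y)}h\le Kr^{n-2+a}$ for all $y\in B_{3/4}$ and $r\le\frac1{32}$. Then $\|u\|_{C^a(B_{1/2})}\le C(n,a)(K+M)$.*

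*Proof.* The function $h\mathbf 1_{B_{3/4}}$ satisfies the same bound on all balls, with constant $CK$. Let $w$ be its Newtonian potential and $j=\lfloor a\rfloor$. Summing over dyadic annuli gives $|w|+|D^jw|\le CK$ in $B_1$. With $d=|x-x'|$, it also gives
$$|D^jw(x)-D^jw(x')|\le CK\sum_{i\le 2}(2^id)^{a-j}+CKd\sum_{i\ge1}(2^id)^{a-j-1}\le CKd^{a-j}.$$
Finally, $u-w$ is harmonic in $B_{3/4}$, with $L^1$ norm at most $C(K+M)$. ∎

## 3. Proof of Theorem 3(a)

For $k\ge1$ let $c=h+k\,x\cdot\nabla v$. Then $Lc\ge2kh$, and $2hc^+\ge 2hc\geq h^2-k^2|\nabla u|^2$ in $B_1$. Lemma 5 with a fixed cutoff gives
$$\int_{B_{3/4}}h^2\le\frac Ck\int_{B_1}h^2+Ck^2\int_{B_1}|\nabla u|^2 .$$
We combine this with the interior $W^{2,2}$ estimate for $\Delta$ and the interpolation inequality
$$\|u\|_{W^{1,2}}\le\epsilon\|D^2u\|_{L^2}+C_\epsilon\|u\|_{L^1}. \tag{3}$$
Choose first $k$ large and then $\epsilon$ small. After rescaling we obtain, for every $\varepsilon>0$ and every ball $B_\rho(y)\Subset B_1$,
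$$\rho^{n+4}\int_{B_{\rho/2}(y)}|D^2u|^2\le\varepsilon\rho^{n+4}\int_{B_\rho(y)}|D^2u|^2+C_\varepsilon M^2. \tag{4}$$

We conclude with L. Simon's absorption argument. Fix $R<1$, and let $S<\infty$ be the supremum of the left side of (4) over all $B_\rho(y)\subset B_R$. Cover $B_{\rho/2}(y)$ by a dimensional number of balls $B_{\rho/8}(y_i)$ with $y_i\in B_{\rho/2}(y)$. Apply (4) on each $B_{\rho/4}(y_i)$. Since $B_{\rho/2}(y_i)\subset B_R$, this yields $S\le C(\varepsilon S+C_\varepsilon M^2)$. Hence $S\le CM^2$. Let $R\uparrow1$ and use (3) on $B_{1/2}$. ∎

## 4. A weighted inequality

In Sections 4 to 7, $3\le n\le9$ and $\alpha=\alpha_n$. Write $x=r\theta$ with $r=e^s$ and $\theta\in S=S^{n-1}$. A prime on a function of $(s,\theta)$ denotes $\partial_s=x\cdot\nabla$. Put
$$G=r^2h=v''+(n-2)v'+\Delta_Sv\ge0.$$

Let $\sigma(s)$ be smooth, with $0<\sigma\le\alpha$ and $0\le\sigma'\le1$. Define
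$$\kappa=n-2+\sigma,\qquad \omega=\sigma'+|\sigma''|,\qquad c=\Delta_Sv+\kappa v'.$$
Then
$$G-c=v''-\sigma v'. \tag{5}$$
We use four functions of $s$:
$$N=\int_Sc^2,\qquad Q=\int_S|\nabla_S(v'-\sigma v)|^2,\qquad W=\int_S\big(v'^2+|\nabla_Sv|^2\big),$$
$$\Theta=\int_S\Big(\frac\kappa2v'^2-\nabla_Sv'\cdot\nabla_Sv+\frac\sigma2|\nabla_Sv|^2\Big).$$
Note that
$$N+|\Theta|\le C\int_S\big(r^2|\nabla u|^2+r^4|D^2u|^2\big). \tag{6}$$

**Proposition 7.** *Let $\gamma\in[0,1]$, and let $\Psi(s)>0$ solve $\Psi'=-2(\sigma+\gamma)\Psi$. Let $\zeta\in C^1_c((-\infty,0))$ satisfy $0\le\zeta\le1$ and $|\zeta'|\le2$. Then*
$$\int\Psi\zeta^2\big[(\alpha-\sigma)N+Q\big]ds\le C\int\Psi\zeta^2\big[\omega(N+W)+\gamma(N+|\Theta|)\big]ds+C\int\Psi|\zeta'|(N+|\Theta|)\,ds .$$

*Proof.* By Lemma 4, in $B_1\setminus\{0\}$,
$$r^2Lc\ge2\kappa G+2\sigma'v''+\big(\sigma''+(n-2)\sigma'\big)v'.$$
Substitute $v''=G-c+\sigma v'$ and discard $2\sigma'G\ge0$. This gives
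$$r^2Lc\ge2\kappa G-C\omega(|c|+|v'|).$$

Apply Lemma 5 with $\eta=\zeta\,(r^{2-n}\Psi/\kappa)^{1/2}$. With $b=\sigma+\frac{n-2}2$, we have
$$\eta'=\Big[\zeta'-\Big(b+\gamma+\frac{\sigma'}{2\kappa}\Big)\zeta\Big]\Big(\frac{r^{2-n}\Psi}\kappa\Big)^{1/2}.$$
Since $dx=r^n\,ds\,d\theta$ and $Gc^+\ge Gc$, we get
$$\int\Psi\zeta^2\Big[2\int_SGc-\frac{b^2}\kappa N\Big]ds\le C\int\Psi\zeta^2\big[\omega(N+W)+\gamma N\big]ds+C\int\Psi|\zeta'|N\,ds. \tag{7}$$

Next we compute $\int_SGc$. Since $v\in W^{3,2}_{\rm loc}$, the function $\Theta$ is locally absolutely continuous, and
$$\Theta'=\frac{\sigma'}2W+\int_S\big(\kappa v'v''-\nabla_Sv''\cdot\nabla_Sv-|\nabla_Sv'|^2+\sigma\nabla_Sv'\cdot\nabla_Sv\big).$$
Therefore
$$\Theta'-2\sigma\Theta+Q-\frac{\sigma'}2W=\int_S\big[\kappa v'(v''-\sigma v')-\nabla_S(v''-\sigma v')\cdot\nabla_Sv\big]=\int_S(v''-\sigma v')\,c .$$
By (5), this says
$$\int_SGc=N+Q-\frac{\sigma'}2W+\Theta'-2\sigma\Theta. \tag{8}$$
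An integration by parts gives
$$\int\Psi\zeta^2(\Theta'-2\sigma\Theta)\,ds=2\int\Psi(\gamma\zeta^2-\zeta\zeta')\Theta\,ds.$$

Insert these two identities in (7). The coefficient of $Q$ on the left is $2$. The coefficient of $N$ is
$$\frac{2\kappa-b^2}\kappa=\frac{n-1-(b-1)^2}\kappa=\frac{(\alpha-\sigma)\big(\sqrt{n-1}+b-1\big)}\kappa\ge\frac{\alpha-\sigma}{2n}.$$
All remaining terms have the form stated on the right. ∎

**Lemma 8.**

*(i) If $\sigma$ takes values in a compact set $J\subset(0,2)\setminus\{1\}$, then $W\le C(n,J)(N+Q)$.*

*(ii) If $\sigma\equiv1$, then $|\Theta|\le C(N+Q)$. Moreover, $N+Q\le Cr^4\int_S|D^2u|^2$.*

*Proof.* Fix $s$ and expand in orthonormal spherical harmonics. For a harmonic of degree $l$, let $\mu=l(l+n-2)$, and let $Y$ and $X$ be the coefficients of $v$ and $v'$. Put $d=X-\sigma Y$ and $q=\kappa X-\mu Y$. Then
$$N=\sum q^2,\quad Q=\sum\mu d^2,\quad W=\sum(X^2+\mu Y^2),\quad 2\Theta=\sum(\kappa X^2-2\mu XY+\sigma\mu Y^2).$$

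(i) For $l=0$ we have $X=q/\kappa$. For $l\ge1$,
$$q-\kappa d=(\sigma-l)(\sigma+l+n-2)\,Y.$$
Hence $\mu|Y|\le C(n,J)(|q|+|d|)$. Since $X=d+\sigma Y$ and $\mu\geq 2$, the claim follows.

(ii) Now $\kappa=n-1$, and each summand of $2\Theta$ equals $\mu d^2-(\mu-\kappa)X^2$. For $l=0$ this is $q^2/\kappa$. For $l=1$ it is $\mu d^2$. For $l\ge2$ we have $\mu-\kappa\ge\mu/2$ and $(\mu-\kappa)X=\mu d-q$, so $(\mu-\kappa)X^2\le4(\mu d^2+q^2)$.

The last claim follows from $c=r^2(\Delta v-v_{rr})$ and $\nabla(x\cdot\nabla v-v)=D^2v\,x$. ∎

## 5. Proof of the estimate in Theorem 1

We may assume $0<M<\infty$. Define
$$m(r)=r^{2-n}\int_{B_r}h,\qquad E(r)=\int_{B_r}|x|^{2-n}|\nabla u|^2=\int_{-\infty}^{\log r}W\,ds .$$
By the divergence theorem, $m=\int_Sv'=\kappa^{-1}\int_Sc$. Also, $m(r)\le2^{n-2}m(t)$ for $r\le t\le2r$, because $h\geq0$. Hence
$$m(r)^2\le C\int_{\log r}^{\log2r}N\,ds,\qquad m(r)^2\le CE(2r). \tag{9}$$

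We will prove
$$m(r)\le CMr^\alpha\qquad\text{for }r\le\tfrac18. \tag{10}$$
Applying (10) after rescaling in each ball $B_{1/4}(y)$ gives
$$\int_{B_r(y)}h\le CMr^{n-2+\alpha}\qquad\text{for }y\in B_{3/4},\ r\le\tfrac1{32}. \tag{11}$$
Lemma 6 then gives the estimate of Theorem 1.

### Step 1. A first gradient estimate for $3\le n\le6$

Here $\alpha>1$. Take $\sigma\equiv1$, so that $\omega=0$. By Lemma 8(ii), we can fix a dimensional $\gamma=\gamma_0\in(0,\alpha-1)$ so small that the term containing $\gamma$ in Proposition 7 is absorbed on the left.

Take $\Psi=r^{-2-2\gamma_0}$. Let $\zeta=1$ for $2t\le r\le\frac14$, and $\zeta=0$ for $r\le t$ and for $r\ge\frac12$. By Lemma 8(ii) and $u\in C^2$, the inner cutoff term is $O(t^{2-2\gamma_0})$, so it vanishes as $t\to0$. By (6) and Theorem 3(a), the outer cutoff term is at most $CM^2$. Thus
$$\int_{-\infty}^{\log(1/4)}r^{-2-2\gamma_0}N\,ds\le CM^2.$$
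By (9), $m(r)\le CMr^{1+\gamma_0}$ for $r\le\frac18$. Changing centers as above and using Lemma 6, we obtain
$$\|u\|_{C^{1,\gamma_0}(B_{1/2})}\le CM.$$

Put $P=\nabla u(0)$, so that $|P|\le CM$. Apply the last estimate in $B_\rho$ to $u$ minus its mean, and use Poincaré's inequality. This gives
$$|\nabla u(x)-P|\le C\,\frac{E(\rho)^{1/2}}\rho\Big(\frac{|x|}\rho\Big)^{\gamma_0}\qquad\text{for }|x|\le\rho/2. \tag{12}$$

### Step 2. An inequality between three scales

Let $\sigma_0=1+\gamma_0/2$ if $n\le6$, and $\sigma_0=\alpha/2$ if $7\le n\le9$. In both cases $J=[\sigma_0,\alpha]\subset(0,2)\setminus\{1\}$ and $\delta_0:=\alpha-\sigma_0\in(0,1)$. We claim that
$$E(\rho)\le CM^2\rho^{2\alpha}+C\tau^{-2\sigma_0}E(\tau\rho)\qquad\text{for }0<\rho\le\tfrac14,\ 0<\tau\le\tfrac12. \tag{13}$$

For $\varepsilon\in(0,1)$, use Proposition 7 with $\gamma=0$ and
$$\sigma=\alpha-\delta,\qquad \delta=\frac{\delta_0}{1+(r/\rho)^\varepsilon},\qquad\Psi=r^{-2\alpha}\big(1+(\rho/r)^\varepsilon\big)^{-2\delta_0/\varepsilon}.$$
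Then $\Psi'=-2\sigma\Psi$ and $\sigma'=\varepsilon\delta(1-\delta/\delta_0)\in[0,1]$. Also $|\sigma''|\le\varepsilon^2\delta$, so $\omega\le2\varepsilon\delta$.

By Lemma 8(i), $\delta W\le C(\delta N+Q)$. Hence $\omega(N+W)\le C\varepsilon(\delta N+Q)$. Fix $\varepsilon=\varepsilon(n)$ small enough to absorb this term. We obtain
$$\int\Psi\zeta^2\delta\,W\,ds\le C\int\Psi|\zeta'|(N+|\Theta|)\,ds. \tag{14}$$

The weight is decreasing and satisfies
$$\Psi\le r^{-2\alpha},\qquad\Psi\le\rho^{-2\alpha}(\rho/r)^{2\sigma_0},\qquad\Psi\delta\ge C^{-1}\rho^{-2\alpha}\ \text{ for }r\le\rho .$$
Let $\zeta=1$ for $\tau\rho/2\le r\le\frac14$, and $\zeta=0$ for $r\le\tau\rho/4$ and for $r\ge\frac12$. As before, the outer cutoff contributes at most $CM^2$ to (14).

For the inner cutoff, put $t=\tau\rho$. By (6), Theorem 3(a) in $B_t$ applied to $u$ minus its mean, and Poincaré's inequality,
$$\int_{\log(t/4)}^{\log(t/2)}(N+|\Theta|)\,ds\le Ct^{2-n}\int_{B_t}|\nabla u|^2\le CE(t).$$
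So (14) gives
$$\rho^{-2\alpha}\big(E(\rho)-E(\tau\rho)\big)\le CM^2+C\rho^{-2\alpha}\tau^{-2\sigma_0}E(\tau\rho),$$
which proves (13).

### Step 3. The case $7\le n\le9$

Here $\sigma_0<1$, while $E(\tau\rho)=O(\tau^2)$ as $\tau\to0$. So (13) gives $E(\rho)\le CM^2\rho^{2\alpha}$, and (9) gives (10).

### Step 4. The case $3\le n\le6$

By (12),
$$E(\tau\rho)\le C|P|^2\tau^2\rho^2+C\tau^{2+2\gamma_0}E(\rho).$$
Insert this in (13). The coefficient of $E(\rho)$ on the right is $C\tau^{\gamma_0}$. Fixing $\tau$ small, we get
$$E(\rho)\le C\big(M^2\rho^{2\alpha}+|P|^2\rho^2\big)\qquad\text{for }\rho\le\tfrac14. \tag{15}$$
If $P=0$, this and (9) prove (10).

If $P\neq 0$, set $\rho_0=\min\{\frac14,(|P|/M)^{1/(\alpha-1)}\}$. Since $|P|\le CM$,
$$M\rho_0^{\alpha-1}\le|P|\le CM\rho_0^{\alpha-1}.$$
Thus (15) and (9) prove (10) for $\rho_0/2\le r\le\frac18$. Moreover, $E(\rho_0)\le C|P|^2\rho_0^2$.

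Below the scale $\rho_0$ the solution is almost linear, and we use this to bound $V$. By (12), there is a dimensional $\vartheta\in(0,\frac12)$ such that, with $\rho_1=\vartheta\rho_0$,
$$|u(x)-u(0)-P\cdot x|\le\tfrac18|P||x|\qquad\text{in }B_{\rho_1}.$$
Let $B'\subset B_{\rho_1}$ be the ball of radius $\rho_1/4$ centered at $\frac34\rho_1P/|P|$. Then
$$\sup_{B_{\rho_1/4}}u\le u(0)+\tfrac9{32}|P|\rho_1<u(0)+\tfrac38|P|\rho_1\le\inf_{B'}u .$$
Since $f'$ is nondecreasing and $u$ is stable in $B'$,
$$\sup_{B_{\rho_1/4}}V\le\inf_{B'}V\le\lambda_1(B')=\Lambda^2\rho_1^{-2},$$
where $\lambda_1$ is the first Dirichlet eigenvalue and $\Lambda=\Lambda(n)$.

By Lemma 4, $\Delta h+\Lambda^2\rho_1^{-2}h\ge0$ in $B_{\rho_1/4}$. So $h(x)\cosh(\Lambda z/\rho_1)$ is subharmonic in $B_{\rho_1/4}\times\mathbb R$. The mean value inequality gives
$$\sup_{B_{\rho_1/8}}h\le C\rho_1^{-n}\int_{B_{\rho_0/2}}h\le CM\rho_0^{\alpha-2}.$$

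For $r\le\rho_1/8$ we conclude that $m(r)\le CMr^2\rho_0^{\alpha-2}\le CMr^\alpha$, because $\alpha<2$. For $\rho_1/8\le r\le\rho_0/2$ we have $m(r)\le Cm(\rho_0/2)\le CMr^\alpha$. This proves (10). ∎

## 6. Proof of Theorem 2

Write $p=p_n$, so that $\alpha p=2-\alpha$.

**Lemma 9.** *Let $f$ be nonnegative, nondecreasing and convex on $[0,T)$, and let $0\le u<T$ be stable in $B_1$. Then*
$$(u(x)-t)^pf(t)\le C(n)M^{1+p}\qquad\text{for }x\in B_{1/2},\ 0\le t<u(x).$$

*Proof.* The mean of $u$ over $\partial B_r(x)$ has derivative $-|\partial B_r|^{-1}\int_{B_r(x)}h$ in $r$. By (11), the mean $\bar u_r$ of $u$ over $B_r(x)$ therefore satisfies
$$\bar u_r\ge u(x)-C_0Mr^\alpha\qquad\text{for }r\le\tfrac1{32}.$$
By Theorem 1, we may enlarge $C_0$ so that $u\le C_0M\,32^{-\alpha}$ in $B_{1/2}$. Then there is $r\le\frac1{32}$ with $C_0Mr^\alpha=u(x)-t$. Monotonicity, Jensen's inequality and (11) give
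$$f(t)\le f(\bar u_r)\le\frac1{|B_r|}\int_{B_r(x)}h\le CMr^{\alpha-2}\le CM^{1+p}(u(x)-t)^{-p}.\qquad∎$$

*Proof of (a).* For $n\le6$ we have $p<1$. Integrating the bound on $f(t)$ over $0<t<u(x)$ gives
$$F(u(x))\le CM^{1+p}u(x)^{1-p}\le CM^2 .$$

*Proof of (b).* If $p<1$ and (2) fails, then $f$ is integrable. So (2) holds when $n\le6$ and $\int_0^1f=\infty$.

Suppose $-\Delta u=\lambda f(u)$ in $B_d(x)$, with $\lambda\ge\lambda_0$, and that $u$ is stable with $0\le u<1$. Rescaling Lemma 9 gives
$$\lambda_0d^2(u(x)-t)^pf(t)\le C_1(n)\qquad\text{for }0\le t<u(x).$$
By (2), we can choose $t<1$ with $\lambda_0d^2\big(\frac{1-t}2\big)^pf(t)>C_1(n)$. Then
$$u(x)<\frac{1+t}2, \tag{16}$$
and $t$ depends only on $n,f,d,\lambda_0$. This proves the interior statement.

Near the boundary we use the following result [3, Theorem 1.5]. Let $\Omega$ be a bounded $C^3$ domain, $n\le9$, and let the nonlinearity be nonnegative, nondecreasing and convex on $\mathbb R$. Then stable solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ with zero boundary values satisfy $\|u\|_{C^a(\overline\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}$ for some $a=a(n)>0$.

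To apply it, extend $f$ affinely beyond $\max u$, and by $(f(0)+f'(0)t)^+$ for $t<0$. Since $0\le u<1$, there is $d=d(\Omega)>0$ such that $u\le\frac12$ within distance $d$ of $\partial\Omega$. At all other points (16) applies.

In particular, $f(u_\lambda)$ stays bounded as $\lambda\uparrow\lambda^*$. Elliptic regularity shows that $u^*$ is classical. ∎

**Remark.** For the interior bound in (b), it suffices that $f\ge0$ satisfy (2) and be convex near $1$. Indeed, $f$ is then convex and nondecreasing on some $[t_0,1)$. The interior Hölder estimate [3, Theorem 1.2], which needs only $f\ge0$, gives $d=d(n,t_0)>0$ such that $u>t_0$ in $B_d(x)$ whenever $x\in B_{1/2}$ and $u(x)\ge\frac{1+t_0}2$. Now apply Lemma 9 to $u-t_0$ in that ball and argue as above.

## 7. Sharpness

We use the classical radial examples (compare [1, 6, 8]). Let $g(t)=At^{-p}$ with $A=\alpha(n-2+\alpha)$. Then
$$\Delta r^\alpha=g(r^\alpha),\qquad -g'(r^\alpha)=\frac{(2-\alpha)(n-2+\alpha)}{r^2}=\frac{(n-2)^2}{4r^2}.$$
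Let $w$ be the smooth radial solution of $\Delta w=g(w)$ with $w(0)=1$. It is increasing and exists on all of $\mathbb R^n$. Put $z=w-r^\alpha$.

By convexity of $g$, we have $\Delta z+\frac{(n-2)^2}{4r^2}z\ge0$ for $r>0$. Equivalently, $r\,\partial_r(r^{(n-2)/2}z)$ is nondecreasing. This quantity tends to $0$ at the origin, so $r^{(n-2)/2}z$ is nondecreasing. Since $z(0)=1$, we get $z>0$. Then $\Delta z<0$ for $r>0$, and $r^{n-1}z_r\to0$ at the origin, so $z\le1$.

The functions $u_\varepsilon(x)=1-\varepsilon^\alpha w(x/\varepsilon)$ are therefore smooth solutions of $-\Delta u=A(1-u)^{-p}$, with
$$|x|^\alpha<1-u_\varepsilon\le|x|^\alpha+\varepsilon^\alpha.$$
They are stable by Hardy's inequality, and they converge uniformly to $1-|x|^\alpha$. So Theorem 1 fails for every exponent above $\alpha_n$, which completes its proof. The solution $u_1$ shows that $o$ cannot be replaced by $O$ in the Liouville theorem.

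Finally, for small $\varepsilon$ the functions $u_\varepsilon(x/2)$ take values in $[0,1)$ on $B_1$, and $u_\varepsilon(0)\to1$. So the interior bound in Theorem 2(b) fails for $f(t)=\frac A4(1-t)^{-p_n}$. Since $p_7>1$, dimension 6 is optimal for nonintegrable $f$.

## 8. Proof of Theorem 3(b)

Let $u=u_\lambda$ with $\lambda<\lambda^*$. Put $v=-u$, $h=\lambda f(u)$, $h_0=\lambda f(0)$ and $V=\lambda f'(u)\geq0$. Then $u\in W^{3,q}(\Omega)$ for all $q<\infty$. Constants may now depend on $f$ and $\Omega$, but not on $\lambda$.

**Nedev's bound [9].** We recall its proof. Let $\tilde f=f-f(0)$ and $K(t)=\int_0^tf'^2$. Stability with $\xi=\tilde f(u)$, together with the equation tested with $K(u)$, gives $\int f'(u)\tilde f(u)^2\le\int f(u)K(u)$. Hence
$$\int_\Omega f(u)\,(f'\tilde f-K)(u)\le f(0)\int_\Omega f(u)f'(u).$$
The function
$$(f'\tilde f-K)(t)=\int_0^tf'(\tau)\big(f'(t)-f'(\tau)\big)\,d\tau$$
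is nonnegative. By Fatou's lemma, its ratio to $f'(t)$ tends to $\infty$ as $t\uparrow T$. It follows that $\int_\Omega f(u)f'(u)\le C$.

Moreover, $\int V|\nabla u|^2=\int\nabla h\cdot\nabla u=\int(h-h_0)h\le\|h\|_{L^2}^2$. Therefore
$$\int_\Omega(u+V+Vh)\le C,\qquad\int_\Omega V|\nabla u|\le C\|h\|_{L^2}. \tag{17}$$

**Local estimate.** For small $\rho$ and $y\in\overline\Omega$, there is a smooth vector field $X$ on $B_{2\rho}(y)$, tangent to $\partial\Omega$, with
$$|DX-I|\le C\rho,\qquad|X|+|D^2X|\le C.$$
If the ball misses $\partial\Omega$, take $X=x-y$. Otherwise take $X=(D\Phi)^{-1}\Phi$, where $\Phi$ flattens the boundary and vanishes at a point of $\partial\Omega\cap B_{2\rho}(y)$.

Let $k=\rho^{-3}$ and $c=h-h_0+kX\cdot\nabla v$. By Lemma 4,
$$Lc\ge2kh-h_0V-Ck\big(\rho|D^2u|+|\nabla u|\big).$$
We also have
$$|c|\le h+Ck|\nabla u|,\qquad 2hc^+\ge h^2-C_\rho(1+|\nabla u|^2).$$

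Let $\eta$ be a cutoff supported in $B_{2\rho}(y)$, equal to $1$ on $B_\rho(y)$, with $|\nabla\eta|\le 2/\rho$. Since $c=0$ on $\partial\Omega\cap B_{2\rho}(y)$, we have $c^+\eta\in W^{1,2}_0(\Omega)$. So the proof of Lemma 5 applies. Dividing by $k$ and using Young's inequality, we get
$$\int_{\Omega\cap B_\rho(y)}h^2\le C\rho\int_{\Omega\cap B_{2\rho}(y)}|D^2u|^2+C_\rho\int_{\Omega\cap B_{2\rho}(y)}\big(1+|\nabla u|^2+Vh+V|\nabla u|\big).$$

**Conclusion.** Sum over a cover of $\overline\Omega$ by balls $B_\rho(y_i)$ whose doubles have dimensionally bounded overlap. By (17),
$$\|h\|_{L^2}^2\le C\rho\|D^2u\|_{L^2}^2+C_\rho\big(1+\|\nabla u\|_{L^2}^2+\|h\|_{L^2}\big).$$
Since $\|u\|_{W^{2,2}(\Omega)}\le C\|h\|_{L^2(\Omega)}$, the first term on the right is absorbed for a fixed small $\rho$. The gradient term is then absorbed using (3) on $\Omega$ and (17). Thus $\|u_\lambda\|_{W^{2,2}(\Omega)}\le C$, and letting $\lambda\uparrow\lambda^*$ gives $u^*\in W^{2,2}(\Omega)$. ∎

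## References

1. R. Bruera, X. Cabré, *Regularity of stable solutions to the MEMS problem up to the optimal dimension 6*, arXiv:2507.20916.
2. X. Cabré, A. Capella, *Regularity of radial minimizers and extremal solutions of semilinear elliptic equations*, J. Funct. Anal. 238 (2006).
3. X. Cabré, A. Figalli, X. Ros-Oton, J. Serra, *Stable solutions to semilinear elliptic equations are smooth up to dimension 9*, Acta Math. 224 (2020), 187–252.
4. M. G. Crandall, P. H. Rabinowitz, *Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems*, Arch. Ration. Mech. Anal. 58 (1975), 207–218.
5. A. Figalli, F. Franceschini, *Stable semilinear elliptic equations: ε-regularity à la Brezis and dimensional bounds for the singular set*, arXiv:2606.21546.
6. N. Ghoussoub, Y. Guo, *On the partial differential equations of electrostatic MEMS devices: stationary case*, SIAM J. Math. Anal. 38 (2007).
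7. L.-H. Huang, Y. Zhou, W. Zou, *Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities*, arXiv:2610.21641.
8. F. Mignot, J.-P. Puel, *Sur une classe de problèmes non linéaires avec non linéarité positive, croissante, convexe*, Comm. Partial Differential Equations 5 (1980).
9. G. Nedev, *Regularity of the extremal solution of semilinear elliptic equations*, C. R. Acad. Sci. Paris Sér. I Math. 330 (2000).
10. F. Peng, S. Villegas, *Regularity of stable radial solutions to semilinear elliptic equations in MEMS problems*, arXiv:2602.21115.
11. S. Villegas, *Sharp estimates for semi-stable radial solutions of semilinear elliptic equations*, J. Funct. Anal. 262 (2012).
12. S. Villegas, *Boundedness of extremal solutions in dimension 4*, Adv. Math. 235 (2013).
13. Y. Xiao, *Universal Hölder estimates for stable solutions to semilinear equations of fractional order*, arXiv:2610.24727.
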